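\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\hvol}{\widehat{\vol}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
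\newcommand{\fq}{\mathfrak q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title[Galois towers over klt schemes]{Galois towers over Kawamata log terminal
schemes in mixed characteristic, without resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

An étale cover of the regular locus of a normal scheme $X$ extends to a finite
cover of $X$, which may branch over the singular points. This raises a question.
\begin{quote}
In a tower of such covers, all Galois over $X$, can new branching appear
infinitely often?
\end{quote}
Greb, Kebekus and Peternell \cite{GKP} showed that it cannot if $X$ is a complex
quasi-projective variety with Kawamata log terminal (klt) singularities. Their
proof depends on the Minimal Model Program, and so on resolution of
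singularities.

We extend their theorem to schemes of any dimension over $\bZ$, over $\bZ_p$ or
over a perfect field. The hypotheses involve only discrepancies of divisors. No
resolution is assumed to exist, no prime is excluded, and the covers may be
wildly ramified. The main new tool, Theorem~\ref{thm:approx}, constructs divisors
of small discrepancy in situations where no regular model is available.

\subsection{Simplified version of the main result}

Throughout, $\Lambda$ is either a perfect field or a Dedekind domain of
characteristic zero with perfect residue fields. A \emph{$\Lambda$-variety} is an
integral, separated, flat $\Lambda$-scheme of finite type.

\begin{defn}
A klt pair $(X,\Delta)$ is \emph{uniformly klt} if its log canonical thresholds
are positive: for every affine open $U\subseteq X$ and every non-zero function
$f$ on $U$, the pair $(U,\Delta+\eps\ddiv f)$ is log canonical for some $\eps>0$.
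\end{defn}

\begin{thm}\label{thm:simple}
Let $X$ be a normal $\Lambda$-variety such that $(X,\Delta)$ is uniformly klt for
some $\Delta$. Let
\[
X=Y_0\xleftarrow{\ \gamma_1\ }Y_1\xleftarrow{\ \gamma_2\ }Y_2
\xleftarrow{\ \gamma_3\ }\cdots
\]
be finite surjective morphisms of normal integral schemes, étale in codimension
one, such that each $Y_i\to X$ is Galois. Then $\gamma_i$ is étale for all large
$i$.
\end{thm}

\begin{prop}[Criteria for uniformity]\label{prop:crit}
A klt pair on a $\Lambda$-variety is uniformly klt in each of the following cases.
\begin{enumerate}
\item It has a log resolution. This holds over fields of characteristic zero,
and whenever $\dim X\le3$.
\item The ring $\Lambda$ has characteristic zero, and for every non-zero
$d\in\Lambda$ the pair $(X,\Delta+\eps\ddiv d)$ is log canonical for some $\eps>0$.
\end{enumerate}
\end{prop}

By the first case, Theorem~\ref{thm:simple} contains \cite[Thm.~1.1]{GKP}. The
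second case gives the following statement in every dimension.

\begin{cor}
Let $(X,\Delta)$ be a pair on a $\bZ_p$-variety with special fibre $X_p$. The
conclusion of Theorem~\ref{thm:simple} holds if the generic fibre of $(X,\Delta)$
is klt and $(X,\Delta+\eps X_p)$ is log canonical for some $\eps>0$. In particular
it holds for all locally stable families with klt generic fibre, and for all klt
pairs with $X_p\subseteq\supp\Delta$. \qed
\end{cor}

\begin{rem}[What is not proved]
One would like to delete the word ``uniformly'' from Theorem~\ref{thm:simple}. We
do not achieve this in dimension four or more when a residue characteristic is
positive. Section~\ref{sec:sharp} states what is missing.
\end{rem}

\subsection{A sharp local bound}

The local form of the result is an inequality that holds for all klt pairs. It
uses Li's local volume $\hvol$, recalled in Section~\ref{sec:facts}. We call a
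generically separable cover $\gamma:Y\to X$ \emph{admissible} for $\Delta$ if
$\Delta_Y:=\gamma^*\Delta-\Ram\gamma$ is effective, where $\Ram\gamma$ is the
divisor of the different. Covers that are étale in codimension one, or
\emph{quasi-étale}, are admissible.

\begin{thm}[Degrees of local covers]\label{thm:local}
Let $R$ be a complete normal local domain of dimension $n\ge1$, of any
characteristic, with algebraically closed residue field. Let $(R,\Delta)$ be a pair
such that all divisors over the closed point have positive log discrepancy. If
$R\subseteq S$ is an admissible Galois cover with group $G$, then
\[
|G|\cdot\hvol(R,\Delta)\ \le\ \hvol(S,\Delta_S)\ \le\ n^n .
\]
\end{thm}

\subsection{Direct applications}

\begin{thm}[Extension of étale covers]\label{thm:max}
Let $X$ be as in Theorem~\ref{thm:simple}. There is a quasi-étale Galois cover
$\widetilde X\to X$ such that every finite étale cover of $\widetilde X_{\reg}$
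extends to a finite étale cover of $\widetilde X$. For every closed point $x$,
the regular locus of $\Spec\mathcal O^{sh}_{X,x}$ has finite étale fundamental
group.
\end{thm}

\begin{thm}[Log Fano schemes]\label{thm:fano}
Let $k$ be algebraically closed of characteristic $p$, and let $(X,\Delta)$ be a
uniformly klt pair on a projective $W(k)$-variety of positive relative dimension.
If $-(K_X+\Delta)$ is ample, then $X_{\reg}$ has finite étale fundamental group.
\end{thm}

\subsection{Earlier work}

Over $\mathbb C$, the local input of \cite{GKP} is Xu's finiteness theorem
\cite{Xu}, which Braun extended to topological fundamental groups \cite{Braun}.
For varieties in characteristic zero, Theorem~\ref{thm:local} is due to Xu--Zhuang
\cite{XZ} and Liu--Xu \cite{LX}. The theorem of \cite{GKP} has been proved for
strongly $F$-regular schemes \cite{CST,BCGST}, for klt threefolds in
characteristic $p>5$ \cite{CS}, and for BCM-regular schemes in mixed
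characteristic \cite{CLMST}. In those three settings the local groups have order
prime to $p$, which is false for klt singularities in general.

Several known ideas enter our proof. Section~\ref{sec:filt} is modelled on the
test ideals of Ma--Schwede \cite{MS}, Canton's log discrepancies \cite{Canton},
the summation formula \cite{Mus,Tak} and Skoda's theorem. Its maximality argument
is the one used to show that Berkovich spectra are non-empty \cite{Ber}.
Lemma~\ref{lem:test} and Claim~\ref{claim:near} adapt the subadditivity and uniform
approximation theorems of \cite{Tak,ELS}. Corollary~\ref{cor:sum} replaces the
inequality for log canonical thresholds in \cite[Thm.~3.11]{XZ}, and we use it
along the lines of \cite{BLQ}. The passage from local to global follows Stibitz
\cite{Sti}.

\subsection{Outline of the paper}

Section~\ref{sec:main} states the main result. Part~\ref{part:I} extends log
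discrepancies from divisors to filtrations and shows how to return to divisors.
Part~\ref{part:II} proves the theorems and discusses their sharpness.

\section{Main result}\label{sec:main}

The general statement differs from Theorem~\ref{thm:simple} in two ways. As in
\cite[Thm.~2.1]{GKP}, the base may shrink along the tower. In addition, the covers
may branch along the boundary.

\begin{thm}[Main result]\label{thm:main}
Let $(X,\Delta)$ be a uniformly klt pair on a $\Lambda$-variety. Consider dense
open sets $X\supseteq X_0\supseteq X_1\supseteq\cdots$ and a commutative diagram
\[
\begin{CD}
Y_0 @<{\gamma_1}<< Y_1 @<{\gamma_2}<< Y_2 @<{\gamma_3}<< \cdots\\
@V{\eta_0}VV @V{\eta_1}VV @V{\eta_2}VV\\
X_0 @<<< X_1 @<<< X_2 @<<< \cdots
\end{CD}
\]
in which the lower arrows are the inclusions and the $\eta_i$ are admissible
Galois covers. Then the orders of all inertia groups of the $\eta_i$ are bounded by
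a constant that depends only on $(X,\Delta)$, and $\gamma_i$ is étale for all large
$i$.
\end{thm}

\part{Preparations}\label{part:I}

\section{Notation, conventions, and facts used in the proof}\label{sec:facts}

\subsection{Pairs and valuations}

A \emph{cover} is a finite surjective morphism of normal integral schemes. It is
\emph{Galois} if the extension of function fields is. In a \emph{pair}
$(X,\Delta)$, the scheme $X$ is normal, $\Delta$ is an effective $\bQ$-divisor and
$K_X+\Delta$ is $\bQ$-Cartier. A valuation is \emph{divisorial} if it equals
$c\cdot\ord_E$ with $c>0$ and $E$ a prime divisor over $X$. Its log discrepancy
$A=A_{X,\Delta}$ is $c$ times that of $E$. Our reference for these notions is
\cite{Kol}. A valuation centred at the closed point of an $n$-dimensional excellent
local domain is divisorial if and only if its residue field has transcendence
degree $n-1$ over that of the ring \cite[Lem.~2.22]{Kol}.

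\begin{fact}[Restriction of valuations]\label{fact:res}
Let $(X,\Delta)$ be a pair, and let $w$ be a divisorial valuation over one of the
following schemes $Y\to X$. Give $Y$ the crepant pull-back of $\Delta$, and let $v$
be the restriction of $w$ to $X$.
\begin{enumerate}
\item If $Y\to X$ is dominant, generically finite and separable, then $v$ is
divisorial and $A(v)\le A(w)$.
\item If $Y=X\times\bA^1_t$, then $v$ is divisorial or trivial, and
$A(v)\le A(w)-w(t)$. Here the trivial valuation has $A=0$.
\item If $Y$ is the spectrum of a completed strict henselisation of $X$ and $w$ is
centred at its closed point, then $v$ is divisorial and $A(v)=A(w)$.
\end{enumerate}
\end{fact}

In each case the assertion on $v$ follows by counting transcendence degrees, and
log discrepancies can then be compared over the valuation ring of $v$. For (1),
the exponent of the different is at least $e-1$. For (2), the divisor of $v$ and
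$\{t=0\}$ have normal crossings there. For (3), the base change is regular.

\begin{fact}[Izumi inequalities]\label{fact:izumi}
\leavevmode
\begin{enumerate}
\item If $(R_0,\fm_0)$ is an excellent regular local ring, then
$v(f)\le A_{R_0}(v)\cdot\ord_{\fm_0}(f)$ for all $f\in R_0$ and all divisorial $v$.
\item Let $(R,\fm)$ be a complete normal local domain and let $u,v$ be divisorial,
with $u$ centred at $\fm$. Then $v\le Cu$ on $R$ for some constant $C$.
\end{enumerate}
\end{fact}

Item (1) says that a divisor of multiplicity at most one is log canonical. If $v$
is centred at $\fm$, then (2) is Rees' theorem \cite{Rees}. In general, let $N$ be
the norm to a regular subring $R_0$ over which $R$ is finite. By (1),
$v(f)\le v(Nf)\le C\ord_{\fm_0}(Nf)$, and $\ord_{\fm_0}\circ N$ is a sum of
divisorial valuations centred at $\fm$.

\subsection{Volumes}

Let $(R,\fm)$ be a complete normal local domain of dimension $n$.

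\begin{fact}[{\cite[Thm.~6.5]{Cut}}]\label{fact:vol}
For a graded family $(\fa_j)$ of $\fm$-primary ideals, the limits of
$n!\,\ell(R/\fa_j)/j^n$ and of $e(\fa_j)/j^n$ exist and are equal.
\end{fact}

For the ideals $\fa_\lambda(v)=\{f: v(f)\ge\lambda\}$ this limit is $\vol(v)$.
Following \cite{Li}, put
\[
\hvol(R,\Delta):=\inf\{A(v)^n\vol(v) : v\text{ divisorial, centred at }\fm\}.
\]

\subsection{Big Cohen--Macaulay algebras}

Let $R^+$ be the integral closure of $R$ in an algebraic closure $\overline K$ of
its fraction field $K$.

\begin{fact}\label{fact:B}
There is an $\fm$-adically complete $R^+$-algebra $B\ne0$ with these properties.
\begin{enumerate}
\item Every system of parameters of $R$ is a regular sequence on $B$.
\item If $I\subseteq R^+$ is generated by $m$ elements and $z\in R^+$ is integral
over $I^N$, where $N>m$, then $z\in I^{N-m}B$.
\end{enumerate}
\end{fact}

In residue characteristic $p$, take the completion of $R^+$. Then (1) is due to
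Hochster--Huneke \cite{HH92} and Bhatt \cite{Bhatt}. Item (2) follows from
\cite[Thm.~7.1]{HH95} and \cite[Cor.~5.1]{RS}, applied to finite extensions of $R$.
In residue characteristic zero, $R$ is finite over a ring $k[[x_1,\dots,x_n]]$,
which embeds in an ultraproduct of rings $k_i[[x_1,\dots,x_n]]$ of positive
characteristic \cite{AS}. The ultraproduct of their absolute integral closures
contains $R^+$. By \L o\'s' theorem it satisfies (2), and $x_1,\dots,x_n$ is a
regular sequence on it. Its completion satisfies (1) by \cite[Cor.~8.5.3]{BH}.

\begin{lem}\label{lem:free}
Let $R_0\subset R^+$ be a complete regular local ring such that $R'=R\cdot R_0$ is
finite over both $R$ and $R_0$. Assume that powers of regular parameters of $R_0$
form a system of parameters of $R$. Put $\Psi=\Hom_{R_0}(B,R_0)$.
\begin{enumerate}
\item The module $B$ is flat over $R_0$. For every finite $R_0$-module $Q$, the
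maps $1\otimes\psi:Q\otimes B\to Q$, $\psi\in\Psi$, are jointly injective.
\item There is an $R'$-linear map $\rho:B\to R'$ with $\rho(1)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
The parameters of $R_0$ form a regular sequence on the complete module $B$. Hence
$B$ is the completion of a free module, with $1$ among the basis elements.
Completed direct sums are exact on finite modules by Artin--Rees, so $Q\otimes B$
is a completed direct sum of copies of $Q$. This gives (1). The coefficient of $1$
induces an $R'$-linear map $B\to\Hom_{R_0}(R',R_0)$ that does not kill $1$. Its
target is torsion-free of rank one, and so embeds in $R'$.
\end{proof}

\section{Log discrepancies of filtrations}\label{sec:filt}

In Sections~\ref{sec:filt}--\ref{sec:local}, $(R,\fm,k)$ is a complete normal local
domain of dimension $n\ge1$ with $k$ algebraically closed, and $(R,\Delta)$ is a
pair. We fix $B$ as in Fact~\ref{fact:B}.

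\subsection{Bounded filtrations}

Call $z\in R^+$ a \emph{radical} if some power of $z$ lies in $R$. Let $\omega$ be
the canonical module. Choose $r$ and a generator $\sigma$ of the module of the
Cartier divisor $r(K_R+\Delta)$. Embed $\omega\otimes K$ in $\overline K$ by a
$K$-linear map that sends each $\eta$ to an $r$-th root of $\eta^{\otimes r}/\sigma$.
As $\Delta\ge0$, any product of $r$ elements of $\omega$ lies in $R$. So $\omega$
consists of radicals.

For $w=c\cdot\ord_E$, let $a_w(\eta)$ be $c$ times the order of $\eta$ along $E$ as
a rational section of $\omega_Y(E)$, on any model $Y$ containing $E$. By the
definition of log discrepancy,
\[
a_w(\eta)=w(\eta)+A(w).
\]

A \emph{filtration} is a function $\chi:R\to[0,\infty]$ with $\chi(0)=\infty$,
$\chi(1)=0$ and
\[
\chi(f-g)\ge\min\{\chi(f),\chi(g)\},\qquad \chi(fg)\ge\chi(f)+\chi(g),\qquad
\chi(f^l)=l\chi(f).
\]
It is \emph{centred at $\fm$} if it is positive on $\fm$. An element $s$ is
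\emph{$\chi$-multiplicative} if $\chi(sf)=\chi(s)+\chi(f)$ for all $f$. If every
element is, then $\chi$ is a \emph{semivaluation}. A filtration extends to radicals
by $\chi(z)=\chi(z^l)/l$. Expanding $(\eta+\eta')^r$ shows that the ultrametric
inequality holds on $\omega$.

\begin{defn}
Put $\Phi:=\Hom_R(B,\omega)$. For $c\in\mathbb R$, a filtration $\chi$ is
\emph{$c$-bounded} if $\chi(\varphi(z))\ge\chi(z)-c$ for all radicals $z$ and all
$\varphi\in\Phi$.
\end{defn}

Note that $\varphi(b\,\cdot\,)\in\Phi$ whenever $\varphi\in\Phi$ and $b\in B$.

\begin{lem}\label{lem:mon}
Let $z$ be a radical such that $z^l\in R$ is integral over $(f_1,\dots,f_m)$. For
every $N>m$, the element $z$ is a $B$-linear combination of monomials
$\prod f_i^{\alpha_i}$ with $\alpha_i\in\bQ_{\ge0}$ and $\sum\alpha_i=(1-m/N)/l$.
\end{lem}

\begin{proof}
Apply Fact~\ref{fact:B}(2) to $I=(f_1^{1/lN},\dots,f_m^{1/lN})$.
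\end{proof}

\subsection{Operations on bounded filtrations}

Let $\beta:R\to[0,\infty]$ be a function that vanishes on units. Let $\fb_\lambda$
be the ideal generated by the products $\prod f_i$ with $\sum\beta(f_i)\ge\lambda$.
The smallest filtration above $\beta$ is
\[
\langle\beta\rangle(f)=\sup\{\lambda: f^l\in\fb_{l\lambda}\text{ for some }l\ge1\}.
\]
Given a filtration $\chi$, an element $g\in\fm$ and a real number $\theta\ge\chi(g)$,
we say that the smallest filtration $\chi'\ge\chi$ with $\chi'(g)\ge\theta$ is
obtained by \emph{raising $g$ to $\theta$}. In this case $\fb_\lambda$ consists of
the sums $\sum a_ig^i$ with $\chi(a_i)+i\theta\ge\lambda$.

\begin{prop}\label{prop:ops}
Let $\chi_0$ be $c_0$-bounded and let $\chi_1$ be $c_1$-bounded.
\begin{enumerate}
\item The filtration $\langle\chi_0+\chi_1\rangle$ is $(c_0+c_1)$-bounded.
\item Raising $g$ to $\theta$ in $\chi_0$ gives a $(c_0+\theta-\chi_0(g))$-bounded
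filtration.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi$ be the new filtration and let $z$ be a radical. If $\chi(z)=0$, the
required inequality follows from $\chi\ge\chi_0+\chi_1$, respectively
$\chi\ge\chi_0$. Otherwise take $0<\lambda<\chi(z)$.

In case (1), Lemma~\ref{lem:mon} writes $z$ as a $B$-linear combination of radicals
$y$ with $\chi_0(y)+\chi_1(y)\ge\lambda$. Each of them satisfies
$\chi(\varphi(y))\ge\lambda-c_0-c_1$ for all $\varphi\in\Phi$. Hence so does $z$.

In case (2), $z$ is a combination of radicals $y=y_0g^\alpha$ with
$\chi_0(y_0)+\alpha\theta\ge\lambda$. As
$\varphi(y)=g^{\lfloor\alpha\rfloor}\varphi(y_0g^{\{\alpha\}})$, we get
\[
\chi(\varphi(y))\ge\lfloor\alpha\rfloor\theta+\chi_0(y_0)+\{\alpha\}\chi_0(g)-c_0
\ge\lambda-c_0-(\theta-\chi_0(g)).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:zorn}
Let $\chi$ be $c$-bounded.
\begin{enumerate}
\item Let $w\ge\chi$ be a valuation. There is a $c$-bounded $\chi'$ with
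$\chi\le\chi'\le w$ such that every $s\neq0$ with $\chi'(s)=w(s)$ is
$\chi'$-multiplicative.
\item Let $\Sigma\subset R$ be a multiplicative set on which $\chi$ is finite and
additive. There is a $c$-bounded semivaluation $v\ge\chi$ that agrees with $\chi$
on $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\Sigma$ as in (2), put $\chi_\Sigma(f)=\sup_{s\in\Sigma}(\chi(sf)-\chi(s))$.
The terms increase when $s$ is replaced by a multiple in $\Sigma$. Therefore
$\chi_\Sigma\ge\chi$ is a filtration, and the same formula computes it on
radicals. It is $c$-bounded because $\varphi(sz)=s\varphi(z)$. If
$\chi_\Sigma=\chi$, then all elements of $\Sigma$ are $\chi$-multiplicative. The
supremum of a chain of $c$-bounded filtrations is $c$-bounded, so Zorn's lemma
applies below.

For (1), let $\chi'$ be maximal among the $c$-bounded filtrations between $\chi$
and $w$. The set $T=\{s\ne0:\chi'(s)=w(s)\}$ is multiplicative, and
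$\chi'_T\le w$. Hence $\chi'_T=\chi'$.

For (2), let $v\ge\chi$ be maximal among the $c$-bounded filtrations that agree
with $\chi$ on $\Sigma$. Then $v_\Sigma=v$, so the elements of $\Sigma$ are
$v$-multiplicative. If $v(g)<\infty$ and $T=\{1,g,g^2,\dots\}$, it follows that
$v_T$ agrees with $v$ on $\Sigma$. Hence $v_T=v$ and $g$ is $v$-multiplicative. If
$v(g)=\infty$ this is trivially so.
\end{proof}

\subsection{Comparison with log discrepancies}

\begin{prop}\label{prop:comp}
\leavevmode
\begin{enumerate}
\item A divisorial valuation $w$ centred at $\fm$ is $c$-bounded if and only if
$c\ge A(w)$.
\item If $\fq\ne0$ is a prime and $R_\fq$ is regular, then $\ord_\fq$ is
$A(\ord_\fq)$-bounded.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Coordinates.} The $k$-algebra $\gr_wR$ has transcendence degree $n$.
Choose $x_1,\dots,x_n\in\fm$ with algebraically independent initial forms, taking
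$x_1=p$ in mixed characteristic. By prime avoidance we may add elements of a high
power of $\fm$ to $x_2,\dots,x_n$ and obtain a system of parameters. Let $R_0$ be
$k[[x_1,\dots,x_n]]$ or $W(k)[[x_2,\dots,x_n]]$, and identify $\omega$ with
$\Hom_{R_0}(R,R_0)$. Then $\Phi$ consists of the maps
$\varphi_\psi(z)=\psi(z\,\cdot\,)$ with $\psi\in\Hom_{R_0}(B,R_0)$.

The restriction $w|_{R_0}$ is monomial, of log discrepancy $a=\sum w(x_i)$. Let
$w_1=w,w_2,\dots,w_s$ be its extensions to $K$, with completions $K_j$. After
completion, a functional $\eta\in\omega$ is a sum of functionals $\eta_j$ on the
$K_j$. Duality for finite extensions of discrete valuation rings gives
\begin{equation}\label{eq:dual}
a_{w_j}(\eta)=a+\min_{f\in K_j^\times}\bigl(w(\eta_j(f))-w_j(f)\bigr).
\end{equation}
Indeed, let $\varpi$ and $\varpi_0$ be uniformisers upstairs and downstairs, with
$w_j(\varpi)=1$ and $w_j(\varpi_0)=e$. A generator of the canonical module upstairs
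maps $(\varpi^i)$ onto $\varpi_0^{\lfloor i/e\rfloor}$ times the canonical module
downstairs. For this generator the right side of \eqref{eq:dual} is
$\min_i(e\lfloor i/e\rfloor+e-i)=1$, as required.

\emph{Step 2: The valuation $w$ is $A(w)$-bounded.} Let $z$ be a radical with
$w_j(z)>\lambda\geq 0$ for all $j$. The $w_j$ are the Rees valuations of an ideal
generated by powers of the $x_i$ of equal weight. By Lemma~\ref{lem:mon}, $z$ is
therefore a $B$-linear combination of monomials $x^\alpha$ of weight at least
$\lambda$. As $\psi(x^\alpha B)\subseteq x^{\lfloor\alpha\rfloor}R_0$, we obtain
$w(\psi(z))\ge\lambda-a$.

Now let $z$ be any radical and $\eta=\varphi_\psi(z)$. Applying this to $fz$ gives
\[
w(\eta(f))\ge\min_j\bigl(w_j(f)+w_j(z)\bigr)-a
\]
for $f\in R$. By linearity and continuity the same holds for $f\in\prod K_j$.
Taking $f\in K_j$ in \eqref{eq:dual} yields
\begin{equation}\label{eq:upper}
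a_{w_j}(\eta)\ge w_j(z)\quad\text{for all }j.
\end{equation}
For $j=1$ this says that $w(\eta)\ge w(z)-A(w)$.

\emph{Step 3: The constant is optimal.} By weak approximation, choose $f\in R$
with $\lambda:=w_1(f)<w_j(f)$ for $j\ge2$. Let
$R_N=R_0[x_1^{1/N},\dots,x_n^{1/N}]$ and extend $w$ to $R\cdot R_N$. Let
$I\subseteq R_N$ be the ideal of all $\psi'(f)$ with $\psi'\in\Hom_{R_N}(B,R_N)$.
Lemma~\ref{lem:free}(1) with $Q=R_N/I$ gives $f\in IB$. By
Lemma~\ref{lem:free}(2), $\rho(1)f^l\in I^l\,R\cdot R_N$ for all $l$. Hence
$w(\psi'(f))\le\lambda$ for some $\psi'$.

Write $\psi'(f)=\sum b_\beta x^\beta$ with $b_\beta\in R_0$ and
$\beta\in\{0,\frac1N,\dots,\frac{N-1}N\}^n$. Some term has
$w(b_\beta x^\beta)\le\lambda$. Let $\delta=(\frac{N-1}N,\dots,\frac{N-1}N)$ and
$z=x^{\delta-\beta}$. Let $\psi$ be $\psi'$ followed by the coefficient of
$x^\delta$. Then $\eta=\varphi_\psi(z)$ satisfies $\eta(f)=b_\beta$, so
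\[
w(\eta(f))\le\lambda+w(z)-a+a/N .
\]
Since $\eta(f)=\sum\eta_j(f)$, Equation~\eqref{eq:dual} gives an index $j$ with
\[
w_j(f)+a_{w_j}(\eta)\le\lambda+w(z)+a/N .
\]
We have $w_j(z)=w(z)$, so \eqref{eq:upper} forces $j=1$ when $N$ is large. Thus
$w(\eta)\le w(z)-A(w)+a/N$, and (1) follows.

\emph{Step 4: Proof of (2).} Let $y_1,\dots,y_m\in R$ be regular parameters of
$R_\fq$, and let $\ord_\fq(z)>\lambda\ge0$. By Lemma~\ref{lem:mon} there is
$s\notin\fq$ such that $sz$ is a $B$-linear combination of monomials $y^\alpha$ of
degree at least $\lambda$. So $\varphi(z)$ has order at least $\lambda-m$ in the
free module $\omega_\fq$. The number $a_{\ord_\fq}(\varphi(z))$ equals this order
plus $m$. It is therefore at least $\ord_\fq(z)$.
\end{proof}

We also need an estimate that is uniform in the valuation.

\begin{lem}\label{lem:test}
There is a non-zero $h\in R$ with the following property. For every radical
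$z\ne0$ and every divisorial $w$, some $\varphi\in\Phi$ satisfies
$w(\varphi(z))\le w(z)+w(h)/r$.
\end{lem}

\begin{proof}
Choose a complete regular $R_0\subseteq R$ over which $R$ is finite and generically
separable; in characteristic $p$ see \cite{KS}. Let
$\operatorname{Tr}\in\omega=\Hom_{R_0}(R,R_0)$ be the trace, and put
$h=\operatorname{Tr}^r\in R$.

Let $\tau=\{\varphi(z):\varphi\in\Phi\}\subseteq\omega$. The map $f\mapsto fz$ is an
element $\zeta$ of $\Hom_{R_0}(R,B)=\omega\otimes_{R_0}B$, and
$(1\otimes\psi)(\zeta)=\varphi_\psi(z)$. Lemma~\ref{lem:free}(1) with
$Q=\omega/\tau$ shows that $\zeta\in\tau\otimes B$. In dual bases $(b_i)$ and
$(b_i^*)$ over the fraction field of $R_0$ we have $\zeta=\sum b_i^*\otimes b_iz$
and $\sum b_ib_i^*=\operatorname{Tr}$. The multiplication map $\omega\otimes B\to B$
therefore shows that $\operatorname{Tr}\cdot z\in\tau B$.

For divisible $l$, the power $\tau^l$ is an ideal of $R$, and
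Lemma~\ref{lem:free}(2) gives $\rho(1)(\operatorname{Tr}\cdot z)^l\in\tau^l$. Apply
$w$, divide by $l$ and let $l\to\infty$.
\end{proof}

\section{Approximation by divisorial valuations}\label{sec:approx}

\begin{thm}[Approximation]\label{thm:approx}
Let $\chi$ be a $c$-bounded filtration centred at $\fm$, with $\chi(h)<\infty$. For
every $\eps>0$ there is a divisorial valuation $w\ge\chi$, centred at $\fm$, with
$A(w)\le c+\eps$.
\end{thm}

\begin{cor}[Sums of valuations]\label{cor:sum}
Let $v_0$ and $v_1$ be positive multiples of valuations as in
Proposition~\ref{prop:comp}, whose centres meet only in the closed point. For every
$\eps>0$ there is a divisorial valuation $w$, centred at $\fm$, with
\[
w\ge v_0+v_1\text{ on }R\qquad\text{and}\qquad A(w)\le A(v_0)+A(v_1)+\eps .
\]
\end{cor}

\begin{proof}
The filtration $\langle v_0+v_1\rangle$ is centred at $\fm$. It is
$(A(v_0)+A(v_1))$-bounded by Propositions~\ref{prop:comp} and \ref{prop:ops}, and
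finite on $h$ by Fact~\ref{fact:izumi}(2).
\end{proof}

The rest of this section proves Theorem~\ref{thm:approx}. We increase the
transcendence degree of the graded ring one unit at a time.

\subsection*{Step 1: Setup of the induction}

Call $g_1,\dots,g_j\in\fm$ \emph{independent} for a filtration centred at $\fm$ if
their values are rational and their initial forms are algebraically independent
over $k$. Given weights for the $g_i$, a \emph{form} of weight $\mu$ is a non-empty
sum of distinct monomials of weight $\mu$ with unit coefficients. Independence
means that the value of every form equals its weight.

We show by induction on $j\le n$ that for every $c'>c$ there is a $c'$-bounded
semivaluation $v\ge\chi$ with $v(h)<\infty$ and with $j$ independent elements. For
$j=0$, apply Lemma~\ref{lem:zorn}(2) to the powers of $h$. From now on let $v$, $c'$
and $g_1,\dots,g_j$ be given, and fix a small rational number $t>0$.

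\subsection*{Step 2: A divisorial valuation just above $v$}

\begin{claim}\label{claim:near}
There is a $\bQ$-valued divisorial valuation $w\ge v$ for which the $g_i$ are
independent, with $w(g_i)=(1+t)v(g_i)$ and $w(h)\le(1+t)v(h)$.
\end{claim}

\begin{proof}
Let $\lambda$ be a large integer such that all $e_i=\lambda/v(g_i)$ are integers.
Let $u_1,\dots,u_m$ be the Rees valuations of the $\fm$-primary ideal
$\fa=\{f:v(f)\ge\lambda\}$, scaled so that $u_\nu(\fa)=\lambda$. Since
$v(\fa)\ge\lambda$, we have $\min_\nu u_\nu\le v$ on $R$.

Consider the elements $P=P(g_1^{e_1},\dots,g_j^{e_j})$ given by homogeneous
polynomials over $R$ that are non-zero modulo $\fm$. They satisfy
$v(P)=\lambda\deg P\le u_\nu(P)$. Call $u_\nu$ \emph{good} if equality always holds.
For each $u_\nu$ that is not good choose one $P$ with strict inequality, and let
$P_0$ be a high power of the product of these. Then
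\[
\min_\nu u_\nu(hP_0)\le v(h)+\lambda\deg P_0 ,
\]
and the minimum must be attained by a good valuation $u$. So $u(h)\le v(h)$, the
$g_i$ are independent for $u$, and $u(g_i)=v(g_i)$.

Let $0\ne f\in\fm$, and let $\alpha>0$ be rational with
$\alpha v(f)\ge\lambda/r+c'$. As $v$ is $c'$-bounded, $\varphi(f^\alpha)^r\in\fa$
for all $\varphi\in\Phi$. Lemma~\ref{lem:test} gives
$r\alpha\,u(f)+u(h)\ge\lambda$. Hence $v(f)$ is finite and
\[
u(f)\ge\frac{\lambda-v(h)}{\lambda+rc'}\cdot v(f).
\]
For large $\lambda$ we may thus take $w=(1+t)u$.
\end{proof}

We have no bound on $A(w)$. The valuation $w$ serves only as an upper barrier.

\subsection*{Step 3: One more independent element}

Assume that $j<n$. Choose $g\in\fm$ such that $g_1,\dots,g_j,g$ are independent for
$w$. Starting from $v$, raise each $g_i$ to $w(g_i)$, and raise $h$ to $w(h)$ unless
it is a unit. The result lies below $w$. By Proposition~\ref{prop:ops}(2) it is$c''$-bounded, where
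\[
c''=c'+t\Bigl(v(h)+\sum v(g_i)\Bigr).
\]
Lemma~\ref{lem:zorn}(1) enlarges it to a $c''$-bounded filtration $\chi_1\le w$ such
that all elements of
\[
T=\{s\ne0:\chi_1(s)=w(s)\}
\]
are $\chi_1$-multiplicative. The multiplicative set $T$ contains $h$ and all forms in
$g_1,\dots,g_j$.

Put $\theta_0=\chi_1(g)$. If $\theta_0=w(g)$, let $\theta=\theta_0$. Otherwise choose
a rational $\theta$ with $\theta_0\le\theta<\min\{w(g),\theta_0+t\}$. Raising $g$ to
$\theta$ in $\chi_1$ gives a $(c''+t)$-bounded filtration $\chi_2\le w$.

\begin{claim}\label{claim:gauss}
Give $g_i$ the weight $w(g_i)$ and $g$ the weight $\theta$. Let $P$ be the product of
$h^m$ and a form in $g_1,\dots,g_j,g$, and let $\mu$ be $m\,w(h)$ plus the weight of
that form. Then $\chi_2(P)=\mu$.
\end{claim}

\begin{proof}
Clearly $\chi_2(P)\ge\mu$. If $\theta=w(g)$, then $\chi_2(P)\le w(P)=\mu$. So assume
that $\theta<w(g)$, and suppose that $\chi_2(P)>\mu$.

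Write $P=\sum c_ig^i$, where each non-zero $c_i$ lies in $T$ and has value
$\mu-i\theta$. By the definition of $\chi_2$, some power $P^l$ equals $\sum a_ig^i$
with $\chi_1(a_i)+i\theta>l\mu$. Let $d$ be $l$ times the least $i$ with $c_i\ne0$,
and put $\nu=l\mu$. Subtracting the two expressions for $P^l$ gives a relation
$\sum b_ig^i=0$ in which
\[
\chi_1(b_i)\ge\nu-i\theta\ \text{ for all }i,\ \text{ strictly for }i<d,
\qquad w(b_d)=\nu-d\theta .
\]
Define $q$ by the first of the following equations. The second then holds too.
\begin{equation}\label{eq:q}
q=\sum_{i\ge d}b_ig^{i-d},\qquad\qquad g^dq=-\sum_{i<d}b_ig^i .
\end{equation}
Since $w(g)>\theta$, we have $w(q)=\nu-d\theta$.

Let $u\ge\chi_1$ be any semivaluation. Then $u(q)\ge\nu-d\theta$. This follows from
the first equation in \eqref{eq:q} if $u(g)\ge\theta$, and from the second if
$u(g)<\theta$. By Lemma~\ref{lem:zorn}(2), some such $u$ has $u(q)=\chi_1(q)$.
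Hence $q\in T$, and therefore
\[
\chi_1(g^dq)=d\theta_0+\chi_1(q)=\nu-d(\theta-\theta_0).
\]
On the other hand, for $i<d$ we have
\[
\chi_1(b_ig^i)>\nu-i(\theta-\theta_0)\ge\nu-d(\theta-\theta_0).
\]
This contradicts the second equation in \eqref{eq:q}.
\end{proof}

\subsection*{Step 4: End of proof}

By Claim~\ref{claim:gauss}, the elements $g_1,\dots,g_j,g$ are independent for
$\chi_2$. Let $\Sigma$ consist of the products $h^mf$ such that the initial form of
$f$ in $\gr_{\chi_2}R$ is a non-zero polynomial in those of $g_1,\dots,g_j,g$. By the
same claim, $\Sigma$ is multiplicative and $\chi_2$ is finite and additive on it.
Lemma~\ref{lem:zorn}(2) gives a $(c''+t)$-bounded semivaluation above $\chi$ that is
finite on $h$ and has $j+1$ independent elements. As $t$ and $c'-c$ are arbitrarily
small, the induction is complete.

For $j=n$, Claim~\ref{claim:near} shows that $v$ is finite on $R\setminus\{0\}$. The
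residues of $g_i^{e_i}/g_1^{e_1}$, $2\le i\le n$, are algebraically independent, so
$v$ is divisorial. Proposition~\ref{prop:comp}(1) gives $A(v)\le c'$. This proves
Theorem~\ref{thm:approx}. \qed

\part{Covers of klt schemes}\label{part:II}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

The ring $S$ is a complete normal local domain with residue field $k$, and
$(S,\Delta_S)$ is a pair. By Fact~\ref{fact:res}(1), divisors over its closed point
have positive log discrepancy. Put $V=\hvol(S,\Delta_S)$.

\subsection*{Step 1: The bound $V\le n^n$}

Choose a prime $\fp$ outside $\supp\Delta_S$ such that $S_\fp$ is regular and
$\dim S/\fp=1$. The normalisation $O$ of $S/\fp$ is a complete discrete valuation
ring with residue field $k$. Sending $t$ to a uniformiser defines a surjection
$S[[t]]\to O$. Its kernel $\fq$ has height $n$ and lies over $\fp$. As $S\to S[[t]]$
is a regular map, $S[[t]]_\fq$ is regular and $A(\ord_\fq)=n$.

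Let $\fa_j\subset S$ be the reduction modulo $t$ of the symbolic power $\fq^{(j)}$.
The element $t$ is a non-zero divisor on the one-dimensional ring
$S[[t]]/\fq^{(j)}$. The associativity formula for multiplicities gives
\[
\ell(S/\fa_j)=\ell\bigl(S[[t]]_\fq/\fq^j\bigr)\cdot\ell(O/tO)=\binom{j+n-1}{n}.
\]
Hence $e(\fa_j)/j^n\to1$ by Fact~\ref{fact:vol}.

Apply Corollary~\ref{cor:sum} on $S[[t]]$ to $\ord_\fq$ and $j\cdot\ord_t$. We obtain
$w$ with $w(\fq^{(j)})\ge j$, $w(t)\ge j$ and $A(w)\le n+j+\eps$. By
Fact~\ref{fact:res}(3) and (2), the restriction $u=w|_S$ is divisorial with
$A(u)\le n+\eps$. It satisfies $u(\fa_j)\ge j$, so $\vol(u)\le e(\fa_j)/j^n$. Letting
$\eps\to0$ and $j\to\infty$ gives $V\le n^n$.

\subsection*{Step 2: Almost minimising valuations are almost invariant}

Choose a divisorial $v$ centred at the closed point of $S$, with $A(v)=1$ and
$\vol(v)\le V+\eps$. Let $v'$ be a $G$-conjugate of $v$. Write
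$\fa_\lambda=\fa_\lambda(v)$ and $\fb_\lambda=\fa_\lambda(v')$. Lift bases of all the
$k$-vector spaces
\[
(\fa_a\cap\fb_b)\big/(\fa_{>a}\cap\fb_b+\fa_a\cap\fb_{>b})
\]
to elements $e_i\in S$, and put $a_i=v(e_i)$ and $b_i=v'(e_i)$. For fixed $a$, these
spaces are the graded pieces of the filtration that $v'$ induces on
$\fa_a/\fa_{>a}$, which terminates by Fact~\ref{fact:izumi}(2). So the initial forms
of the $e_i$ form a basis of $\gr_vS$, and by symmetry of $\gr_{v'}S$. In particular,
every ideal $I$ of finite colength satisfies
\[
\ell(S/I)\le\#\{i:e_i\notin I\}.
\]

For a function $N(\lambda)$ put
$L_s(N)=s^{n+1}\int_0^\infty N(\lambda)e^{-s\lambda}d\lambda$. All limits below are
taken as $s\to0$. If $n!N(\lambda)/\lambda^n$ tends to $C$, then so does $L_s(N)$. If
$N(\lambda)=\#\{i:c_i<\lambda\}$, then $L_s(N)=s^n\sum e^{-sc_i}$. Thus
$s^n\sum e^{-sa_i}$ and $s^n\sum e^{-sb_i}$ both tend to $\vol(v)$.

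For any $\delta>0$, Corollary~\ref{cor:sum} gives $w\ge(v+v')/2$ with
$A(w)\le1+\delta$, so that $\vol(w)\ge V/(1+\delta)^n$. Since
$\ell(S/\fa_\lambda(w))\le\#\{i:(a_i+b_i)/2<\lambda\}$, we get
\[
\liminf s^n\sum e^{-s(a_i+b_i)/2}\ge V,\quad\text{hence}\quad
\limsup s^n\sum\bigl(e^{-sa_i/2}-e^{-sb_i/2}\bigr)^2\le2\eps .
\]
We also have
$\ell(\fa_\lambda/(\fa_\lambda\cap\fb_\lambda))\le\#\{i:b_i<\lambda\le a_i\}$. By
Cauchy--Schwarz,
\[
\limsup L_s\bigl(\ell(\fa_\lambda/(\fa_\lambda\cap\fb_\lambda))\bigr)
\le\limsup s^n\sum|e^{-sa_i}-e^{-sb_i}|\le\sqrt{8\eps(V+\eps)} .
\]
Summing over the conjugates, the ideals $\fc_\lambda=\bigcap_{g\in G}g(\fa_\lambda)$
satisfy
\[
\limsup L_s\bigl(\ell(S/\fc_\lambda)\bigr)\le V+\eps+|G|\sqrt{8\eps(V+\eps)} .
\]

\subsection*{Step 3: End of proof}

Let $u=v|_R$. By Fact~\ref{fact:res}(1) we have $0<A(u)\le1$, so
$\vol(u)\ge\hvol(R,\Delta)$. Choose a basis $s_1,\dots,s_{|G|}\in S$ of the field
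extension. Let $(s_i^*)$ be the dual basis for the trace form, and choose
$0\ne d\in R$ with all $ds_i^*\in S$. If $f_i\in R$ and $f=\sum f_is_i\in\fc_\lambda$,
then $df_i=\operatorname{Tr}(ds_i^*f)$ lies in $\fa_\lambda(u)$. Hence
\[
\ell(S/\fc_\lambda)\ge|G|\cdot\ell\bigl(R/\fa_{\lambda-u(d)}(u)\bigr).
\]
With Step 2 this gives
$|G|\cdot\hvol(R,\Delta)\le V+\eps+|G|\sqrt{8\eps(V+\eps)}$. Let $\eps\to0$. \qed

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:simple}}

Theorem~\ref{thm:simple} is a special case of Theorem~\ref{thm:main}, which we now
prove.

\subsection{A bound for the inertia groups}

Cover $X$ by finitely many affine open sets $U$ that admit quasi-finite, dominant,
generically étale morphisms $\pi:U\to\bA^s_\Lambda$. Over a perfect field these come
from separable Noether normalisation. Otherwise they exist by
\cite[13.3.1]{EGA}, and are separable because $\Lambda$ has characteristic zero.
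The divisor $\Delta+\Ram\pi$ is $\bQ$-Cartier and is bounded above by the divisor of
a function. As $(X,\Delta)$ is uniformly klt, there is a constant $C\ge1$ such that
\[
A_{U,-\Ram\pi}(w)=A_{X,\Delta}(w)+w(\Delta+\Ram\pi)\le C\cdot A_{X,\Delta}(w)
\]
for all these $U$ and all divisorial $w$.

Let $x\in U$ be a closed point of some $X_i$. Its residue field is perfect. Let $R$
be the completed strict henselisation at $x$, of dimension $n$; we may assume that
$n\ge1$. It is finite over the corresponding regular ring $R_0$ at $\pi(x)$. Let $w$
be divisorial and centred at the closed point of $R$, and put $v=w|_{R_0}$.
Fact~\ref{fact:res} gives $0<A_{R_0}(v)\le C\cdot A(w)$, and Fact~\ref{fact:izumi}(1)
gives
\[
\vol(w)\ge\vol(v)\ge A_{R_0}(v)^{-n}.
\]
Thus $\hvol(R,\Delta)\ge C^{-n}$.

An inertia group of $\eta_i$ over $x$ is the group of an admissible Galois cover of
$R$. By Theorem~\ref{thm:local} its order is at most $(Cn)^n$. Inertia groups grow
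under specialisation, so the bound $(C\dim X)^{\dim X}$ holds at all points.

\subsection{Spreading out étaleness}

The next lemma is a variant of \cite[Thm.~2]{Sti}.

\begin{lem}\label{lem:spread}
Let $Y$ be a normal $\Lambda$-variety, $U\subseteq Y$ a dense open set and
$\xi\in Y$ a point with closure $Z$. There is a dense open $Z^\circ\subseteq Z$ with
the following property. If $V\ni\xi$ is open and $T\to V$ is a Galois cover that is
étale over $U\cap V$ and over $\xi$, then it is étale over $Z^\circ\cap V$.
\end{lem}

\begin{proof}
By de Jong \cite{dJ} there is an alteration $f:Y'\to Y$ with $Y'$ regular. Let $L$
be a finite normal extension of $K(Y)$ containing $K(Y')$. Let $Y''$ be the
normalisation of $Y$ in $L$, and put $\Gamma=\Aut(L/K(Y))$. Shrinking $Y$ around
$\xi$, we can arrange the following.
\begin{enumerate}
\item The image of each irreducible component of $Y'\setminus f^{-1}(U)$ contains
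$\xi$.
\item The inertia group in $\Gamma$ is constant along each irreducible component of
the preimage of $Z$ in $Y''$.
\item There is a finite surjection $Z_1\to Z$, with $Z_1$ integral, such that
$(Y'\times_YZ_1)_{\mathrm{red}}\to Z_1$ is flat with geometrically reduced fibres.
\end{enumerate}
We show that $Z^\circ=Z$ then works. By (1) and purity of the branch locus, the
pull-back of $T$ over its étale locus extends to a finite étale cover $T'$ of
$f^{-1}(V)$. This cover is trivial on the geometric fibre over $\xi$.

In a proper flat family with geometrically reduced fibres, the number of geometric
connected components is locally constant. By (3), $T'$ is therefore trivial on the
geometric fibre over any $x\in Z\cap V$. By proper base change it is trivial on
$Y'\times_Y\Spec\mathcal O^{sh}_{Y,x}$.

Let $I_\xi\subseteq I_x$ be absolute inertia groups at $\xi$ and $x$. We have just
seen that the kernel of $I_x\to\Gamma$ acts trivially on $K(T)$. So does $I_\xi$, by
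assumption. By (2) these two subgroups generate $I_x$. Hence $T$ is étale over $x$.
\end{proof}

\subsection{End of proof}

For $x\in X_i$, let $e_i(x)$ be the order of an inertia group of $\eta_i$ over $x$.
Then $e_{i-1}(x)\le e_i(x)$, with equality if and only if $\gamma_i$ is étale at the
points over $x$. By Noetherian induction it suffices to prove the following for each
irreducible closed $Z\subseteq X$: there are a number $M$ and a dense open
$Z^\circ\subseteq Z$ such that $e_i=e_{i-1}$ on $Z^\circ\cap X_i$ for all $i>M$.

Let $\xi$ be the generic point of $Z$. If $\xi\notin X_M$ for some $M$, then
$Z\cap X_M$ is empty and we are done. Otherwise the sequence $e_i(\xi)$ is bounded,
hence constant from some index $M$ on. By admissibility and purity, every $\eta_i$
is étale over $X_{\reg}\setminus\supp\Delta$. Apply Lemma~\ref{lem:spread} to $Y_M$,
the preimage of this open set, and a point over $\xi$. The lemma covers all the
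morphisms $Y_i\to\eta_M^{-1}(X_i)$ at once. It yields a dense open
$Z^\circ\subseteq Z$ with $e_i=e_M$ on $Z^\circ\cap X_i$ for all $i\ge M$. \qed

\section{Criteria and direct applications}

\subsection{Proof of Proposition~\ref{prop:crit}}

(1) Let $Y\to X$ be a log resolution on which the crepant boundary has coefficients
at most $1-\delta$, where $0<\delta<1$. Then $A_{X,\Delta}\ge\delta A_Y$. A non-zero
function has bounded multiplicities on $Y$, so Fact~\ref{fact:izumi}(1) applies. For
log resolutions in dimension at most three, see \cite{CP,CJS}.

(2) We may assume that $X$ is affine and that $r(K_X+\Delta)$ has a generator
$\sigma$. Let $f\ne0$ be a function. Choose a normal, proper, birational model $Y$
of $X$ whose generic fibre $Y_0$ over $\Lambda$ is a log resolution of
$\Delta+\ddiv f$. Let $E\subset Y_0$ be a reduced normal crossing divisor that
supports $\ddiv f$ and the crepant boundary $\Delta_{Y_0}$. Replacing $r$ by a
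multiple, we have $\Delta_{Y_0}+\frac1r\ddiv f\le E$.

Cover $Y_0$ by finitely many open sets on which $\omega_{Y_0}(E)$ is generated by
forms $\theta_i$ of the shape $d\log y_1\wedge\dots\wedge d\log y_s$. On the $i$-th
set, the rational function $q_i=f\theta_i^{\otimes r}/\sigma$ has no zeros. The
fractional ideal on $Y$ generated by the $q_i$ thus contains $1$ over $Y_0$. Hence
it contains some non-zero $d\in\Lambda$.

Let $w$ be divisorial, and choose $i$ with $w(q_i)\le w(d)$. Applying
Fact~\ref{fact:res}(1) to $(\mathbb P^1_\Lambda)^s$ with its toric boundary shows
that $a_w(\theta_i)\ge0$. Therefore
\[
rA(w)\ge-w(\theta_i^{\otimes r}/\sigma)\ge w(f)-w(d).
\]
By assumption $w(d)\le A(w)/\eps$, so $w(f)\le(r+1/\eps)A(w)$. \qed

\subsection{Proof of Theorem~\ref{thm:max}}

Suppose that no such $\widetilde X$ exists. Then every quasi-étale Galois cover of
$X$ has a quasi-étale cover that is not étale. Taking Galois closures over $X$, as
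in \cite[Sect.~7.1]{GKP}, we obtain a tower that contradicts
Theorem~\ref{thm:simple}.

A connected Galois étale cover of the regular locus of $\Spec\mathcal O^{sh}_{X,x}$
induces a quasi-étale Galois cover of the completion $R$, of the same degree. By
Theorem~\ref{thm:local} this degree is at most $n^n/\hvol(R,\Delta)$, and we have
seen that $\hvol(R,\Delta)>0$. \qed

\subsection{Proof of Theorem~\ref{thm:fano}}

Let $L=-r(K_X+\Delta)$ be very ample and let $C=\Spec\bigoplus_{m\ge0}H^0(X,mL)$,
with induced boundary $\Delta_C$. The total space of $L^{-1}$ maps birationally to
$C$. Its crepant boundary is the pull-back of $\Delta$ plus $1-1/r$ times the zero
section; compare \cite[Prop.~3.14]{Kol}. By Fact~\ref{fact:res}(2), the pair
$(C,\Delta_C)$ is klt and $(C,\Delta_C+\eps\ddiv p)$ is log canonical for small
$\eps$. So $(C,\Delta_C)$ is uniformly klt by Proposition~\ref{prop:crit}.

A quasi-étale Galois cover of $X$ with group $G$ induces one of $C$. That cover has
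a single point over the closed point of the vertex, with residue field $k$. Hence
$G$ is an inertia group, and Theorem~\ref{thm:main} bounds $|G|$. \qed

\section{Examples and sharpness of results}\label{sec:sharp}

\subsection{The local bound is attained}

Let $n\ge3$ and $S=W(k)[[x_2,\dots,x_n]]$. For $m$ prime to $p$, let the $m$-th roots
of unity act on the $x_i$ by scalars, with ring of invariants $R$. The cover
$R\subseteq S$ is quasi-étale of degree $m$. The order valuation of $S$ restricts to
a valuation of $R$ with log discrepancy $n$ and volume $1/m$. Conversely, a
divisorial valuation $u$ centred at the closed point of $R$ extends to a valuation
$w$ of $S$ with $A(w)=A(u)$, by tameness, and $\vol(w)\le m\vol(u)$. So
Fact~\ref{fact:izumi}(1) gives $\hvol(R)=n^n/m$, and both inequalities of
Theorem~\ref{thm:local} are equalities.

\subsection{Wild covers and the hypotheses}

Totaro \cite{Tot} constructs terminal quotients of regular schemes by $\bZ/p$, in
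characteristic $p$ and in mixed characteristic. So local groups of order divisible
by $p$ do occur. The Galois assumption cannot be dropped, even over $\mathbb C$
\cite[Sect.~11.1]{GKP}. Nor can klt be weakened to log canonical: isogenies of an
elliptic curve induce an infinite Galois tower of cones, branched at the vertex at
every step.

\subsection{Klt versus uniformly klt}

The inequality of Theorem~\ref{thm:local} holds for every klt pair, but it bounds
$|G|$ only if $\hvol(R,\Delta)>0$. This is the only place where uniformity is used.
Over $\bZ_p$, a klt counterexample to the conclusion of Theorem~\ref{thm:simple}
would have to carry divisors $E_i$ with $0<A(E_i)/\ord_{E_i}(p)\to0$, by
Proposition~\ref{prop:crit}. It would then admit no log resolution. We have not been
able to exclude such pairs.

\end{document}
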